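\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\A{{\mathbf A}}
\def\C{{\mathbf C}}
\def\N{{\mathbf N}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Pp{{\mathcal P}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\setcounter{tocdepth}{2}
\title[Norms and local uniformization]{Norms, value semigroups and local
uniformization of Abhyankar valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Valuations, Local uniformization, Toric geometry}
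\subjclass[2020]{13A18, 14E15, 14M25}

\begin{abstract}
Given an Abhyankar valuation of an excellent equicharacteristic local domain
with algebraically closed residue field, Teissier has shown that it can be
uniformized. We give a short proof of this theorem, and of the theorem of
embedded toric uniformization for finitely generated semigroups which
accompanies it. Both come from the fact that in a complete local domain with a
rational valuation, two nested ideals with the same values are equal.

The main idea is that after a sufficiently fine toric modification,
normalization and completion, the norm to a power series subring confines the
semigroup of values to the semigroup of that subring. The ring is then regular.
The proof uses neither key polynomials nor the generalized stability theorem,
and there is no induction on the rank or the dimension. It needs no hypothesis
on the residue field, and with a small change it applies in mixed
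characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(R,m)$ be a noetherian local domain with fraction field $K$ and residue
field $k$. By a \emph{valuation of $R$} we mean a valuation $\nu$ of $K$ whose
ring $R_\nu$ dominates $R$. We write $\Phi$ for its value group, $r$ for the
rational rank of $\Phi$, and $k_\nu$ for its residue field. The valuation is
called \emph{rational} when $k_\nu=k$, and \emph{Abhyankar} when
$r+\tr_kk_\nu=\dim R$. Its \emph{semigroup} on $R$ is $\nu(R\setminus\{0\})$.
The ideals $\Pp_\phi=\{f\in R\mid\nu(f)\geq\phi\}$ and
$\Pp^+_\phi=\{f\in R\mid\nu(f)>\phi\}$ define the graded ring
$\gr_\nu R=\bigoplus_\phi\Pp_\phi/\Pp_\phi^+$. For a rational valuation the
nonzero components of this ring are lines over $k$, so that homogeneous elements
generate it exactly when their degrees generate the semigroup.

A \emph{$\nu$-modification} of $R$ is the localization at the center of $\nu$ of
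a finitely generated $R$-subalgebra of $R_\nu$. To \emph{uniformize} $\nu$ is to
find a regular $\nu$-modification. The main theorem of Teissier's paper
\cite[\S7.4]{Te2} is the following.

\smallskip\noindent
\emph{If $R$ is excellent and equicharacteristic and $k$ is algebraically
closed, every Abhyankar valuation of $R$ can be uniformized. If the valuation is
also rational, it becomes monomial on a regular $\nu$-modification, where its
semigroup is therefore finitely generated.}

\smallskip\noindent
He deduces that in the rational case $R_\nu$ is the union of a sequence of
regular local rings connected by birational toric maps. Our purpose is to give a
short proof of these statements. They are contained in Theorem \ref{main}, in
which $k$ is arbitrary.

The proof in \cite{Te2} has two parts. In the first, a complete ring with a
rational valuation whose semigroup is finitely generated is presented as an
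overweight deformation of a toric variety, and is uniformized by one toric
modification of the ambient space. In the second, finite generation is reached
by means of Hironaka's flattening, a tame projection, a Cohen theorem in
infinitely many variables, key polynomials, and the results of \cite{HOST} on
extending valuations to completions.

Other proofs are known for algebraic function fields. Those of Knaf and Kuhlmann
\cite{KK} and of Temkin \cite[\S5]{Tem} assume that $k_\nu$ is separable over
the ground field. They rest on the generalized stability theorem \cite{Ku},
which says that the valued fields in question have no defect. Cutkosky
\cite{Cu2} removed the separability hypothesis. He avoids the stability theorem
by proving that Zariski's uniformization algorithm converges in the completed
local ring, working through the chain of convex subgroups of $\Phi$.

Here is our argument in outline. One reduces at once to the case where $\nu$ is
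rational. After a toric modification and a normalization, the completed local
ring $B$ is finite over a ring $A=k[[x_1,\ldots,x_r]]$ in which the $\nu(x_i)$
form a basis of $\Phi$. In the limit over all toric modifications, the rings $A$
give a valuation ring, and the rings $B$ give its integral closure in a finite
extension, of degree $n$ say. This integral closure is local, being a union of
local rings. Hence conjugate elements have the same value, and at every late
enough stage
\[
n\,\nu(f)=\nu({\rm Norm}\,f)\in\N\nu(x_1)+\cdots+\N\nu(x_r)
\qquad\text{for all } f\in B\setminus\{0\}.
\]
Excellence ensures that completion does not enlarge $\Phi$, so we may divide by
$n$. Thus $B$ has the same semigroup as $A$. Since $B$ is complete, the $x_i$
generate its maximal ideal.

Several ingredients of this are borrowed. Towers of normalized toric
modifications are used in \cite[\S5]{Tem} and \cite{Cu2}. Finite projections of
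the completion to a power series ring with a monomial valuation appear in
\cite[\S7.3]{Te2} and \cite{Cu2}. The limit of the rings $A$ is a ring of series
with support in cones, of the kind studied in \cite{AR}. The use of Chevalley's
theorem to pass from a semigroup to a complete ring is Teissier's
\cite[\S5]{Te1}. The formula for the value of a norm is classical, and the
behavior of extensions of graded rings under $\nu$-modifications has been
studied by Cutkosky \cite{Cu1}. What we add is the observation that the norm,
taken in the limit of the completions, determines the semigroup outright, so
that the defect never has to be examined.

Sections \ref{charts} and \ref{ideals} each contain one lemma. In Section
\ref{embedded} we prove the embedded theorem of the first part of \cite{Te2}.
Section \ref{abh} proves the main theorem and does not depend on Section
\ref{embedded}. Section \ref{mixed} extends it to mixed characteristic, where a
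result over regular bases of dimension at most two, under further hypotheses,
was obtained in \cite[Theorem 1.2]{KK}.

\smallskip
Besides elementary properties of flatness and completion, the main proof uses
the following classical results.
\begin{enumerate}
\item[(C1)] \emph{Abhyankar's inequality} \cite[Theorem 1]{Ab},
\cite[Th\'eor\`eme 9.2]{V}. Every valuation of $R$ satisfies
$r+\tr_kk_\nu\leq\dim R$. If equality holds, then $\Phi\simeq\Z^r$ and $k_\nu$
is a finitely generated extension of $k$.
\item[(C2)] \emph{The dimension inequality} \cite[Theorems 15.5, 15.6]{M}. A
$\nu$-modification $R'$ with residue field $k'$ satisfies
$\dim R'+\tr_kk'\leq\dim R$, with equality if $R$ is universally catenary.
\item[(C3)] \emph{Excellence} \cite[7.8.3]{EGA}. Complete noetherian local
rings, and rings essentially of finite type over an excellent ring, are
excellent. An excellent domain has finite normalization. The completion of a
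reduced (resp.\ normal) excellent local ring is reduced (resp.\ normal).
\item[(C4)] \emph{Extensions of a valuation} \cite[Ch.~VI, \S8, no.~6]{B}. Let
$A$ be a valuation ring of a field $F$ and let $L/F$ be algebraic. The valuation
rings of $L$ which meet $F$ in $A$ are the localizations, at its maximal ideals,
of the integral closure of $A$ in $L$.
\item[(C5)] \emph{Chevalley's theorem} \cite[Ch.~VIII, Theorem 13]{ZS}. If
$(J_i)$ is a decreasing sequence of ideals of a complete noetherian local ring
$(R,m)$, with intersection $J$, then for every $n$ some $J_i$ is contained in
$J+m^n$.
\item[(C6)] \emph{Cohen's theorem} \cite[Theorems 8.4, 28.3 and \S29]{M}. A
complete equicharacteristic noetherian local ring $B$ has a coefficient field
$k$. If $x=(x_1,\ldots,x_r)$ is a system of parameters, then $k[[x]]\subset B$
is a power series ring, and any lifting of a $k$-basis of $B/(x)$ generates $B$
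as a module over it.
\end{enumerate}

\section{Free subsemigroups of an ordered lattice}\label{charts}

Let $\Phi\simeq\Z^r$ be a totally ordered group.

\begin{definition}
A \emph{chart} of $\Phi$ is a semigroup $\sigma=\N\gamma_1+\cdots+\N\gamma_r$,
where $\gamma_1,\ldots,\gamma_r$ are positive and form a basis of $\Phi$.
\end{definition}

Charts exist, since we may change the signs in any basis. They are saturated: if
$\gamma\in\Phi$ and $n\gamma\in\sigma$ for some $n\geq1$, then
$\gamma\in\sigma$. The next lemma goes back to Zariski's use of the Perron
algorithm \cite{Z} and to Elliott \cite{El}. The invariant in the proof is the
one used by Zeillinger \cite{Ze} for Hironaka's polyhedra game.

\begin{lemma}\label{perron}
Every finite subset of $\Phi_{\geq0}$ is contained in a chart.
\end{lemma}

\begin{proof}
It suffices to enlarge a given chart so that it contains a given element
$\gamma=\sum a_i\gamma_i\geq0$. Suppose that some coordinate of $\gamma$ is
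negative. Then another one is positive. Let $a_i>0$ be the largest coordinate
and $a_j<0$ the smallest. Replace the larger of $\gamma_i,\gamma_j$ by their
positive difference. This enlarges the chart. Its effect on the coordinates is
to replace one of $a_i,a_j$ by $a_i+a_j$, which lies strictly between them.
Hence either $\max a-\min a$ decreases, or it is unchanged and fewer coordinates
are equal to $\max a$ or $\min a$. So the process stops, and then no coordinate
is negative.
\end{proof}

The charts therefore form a directed set under inclusion, with union
$\Phi_{\geq0}$. We say that a property holds \emph{for large $\sigma$} if it
holds for all charts containing some fixed chart.

\section{Ideals and their values in a complete ring}\label{ideals}

The following lemma takes the place of the valuative Cohen theorem of
\cite[\S4]{Te2}.

\begin{lemma}\label{chev}
Let $\nu$ be a rational valuation of a complete noetherian local domain $R$, and
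let $I\subset J$ be ideals. If $\nu(I\setminus\{0\})=\nu(J\setminus\{0\})$, then
$I=J$.
\end{lemma}

\begin{proof}
Suppose that $f\in J\setminus I$. Let $T$ be the set of values of the elements
of $f+I$, and put $P=\bigcap_{\phi\in T}\Pp_\phi$. The value group has finite
rational rank, so $T$ is countable, and $P$ is the intersection of a decreasing
sequence of these $\Pp_\phi$. We have $f\in I+\Pp_\phi$ for every $\phi\in T$.
By (C5) and Krull's intersection theorem,
\[
f\in\bigcap_n\,(I+P+m^n)=I+P.
\]
Thus $f+I$ contains an element $g$ of $P$, that is, an element of greatest
value. Since $g\in J\setminus\{0\}$, there is $h\in I$ with $\nu(h)=\nu(g)$.
Since $\nu$ is rational, there is $c\in R$ with $\nu(g-ch)>\nu(g)$. But
$g-ch\in f+I$, a contradiction.
\end{proof}

\section{Finitely generated semigroups and embedded
uniformization}\label{embedded}

Let $R$ be a complete equicharacteristic noetherian local domain, with a chosen
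coefficient field $k$, and let $\nu$ be a rational valuation of $R$. Assume that
$\gr_\nu R$ is finitely generated. Choose nonzero $\xi_1,\ldots,\xi_N\in m$
whose initial forms generate it, so that their values generate the semigroup.
The homomorphism
\[
b\colon\Z^N\to\Phi,\qquad b(e)=\nu(\xi^e),
\]
is surjective. By Lemma \ref{chev}, each ideal $\Pp^+_\phi$ is generated by the
monomials $\xi^e$ with $e\in\N^N$ and $b(e)>\phi$. In particular the $\xi_i$
generate $m$, and they embed $X=\Spec R$ in the formal neighborhood of the
origin of $\A^N(k)$. The next statement is the theorem of \cite[\S5]{Te2}.

\begin{theorem}\label{toric}
In this situation $\nu$ is Abhyankar. There is a regular fan $\Sigma$ with
support $\R^N_{\geq0}$ such that, at the center of $\nu$, the strict transform
of $X$ under the toric map $Z(\Sigma)\to\A^N(k)$ is regular and transversal to
the toric boundary. More precisely, the equations of the boundary components
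through that point restrict to a regular system of parameters, whose values form
a basis of $\Phi$.
\end{theorem}

\begin{proof}
Choose a basis $\ell_1,\ldots,\ell_{N-r}$ of $\ker b$, and write
$\ell_j=a_j-a'_j$ with $a_j,a'_j\in\N^N$. Let $c_j\in k^*$ be the residue of
$\xi^{\ell_j}$. Then $\xi^{a_j}-c_j\xi^{a'_j}$ lies in $\Pp^+_{b(a'_j)}$, so it
is an $R$-linear combination of monomials of value greater than $b(a'_j)$.
Dividing by $\xi^{a'_j}$, we find a finite set $E\subset\Z^N$, on which $b$ is
positive, such that
\begin{equation}\label{binom}
\xi^{\ell_j}-c_j\in\sum_{e\in E}R\,\xi^e\qquad(1\leq j\leq N-r).
\end{equation}
Cut $\R^N_{\geq0}$ by the hyperplanes orthogonal to the $\ell_j$ and to the
elements of $E$. Let $\Sigma$ be a regular subdivision of the resulting fan;
every rational fan has one \cite[Ch.~I, Theorem 11]{KKMS}.

The toric map is proper, so the center of $\nu$ lies in the affine open set of
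some maximal cone of $\Sigma$. The lattice points of the dual cone form a
semigroup $M\supset\N^N$, generated by a basis $m_1,\ldots,m_N$ of $\Z^N$ with
all $b(m_i)\geq0$. By the choice of $\Sigma$, if $e$ is an element of $E$ or one
of the $\ell_j$, then $e$ or $-e$ belongs to $M$. It follows that $E\subset M$,
and that the $m_i$ with $b(m_i)=0$ generate $\ker b$. Number these
$m_{r+1},\ldots,m_N$. Then $b(m_1),\ldots,b(m_r)$ are positive and form a basis
of $\Phi$.

Put $y_i=\xi^{m_i}$. The local ring $R'$ of the strict transform is the
localization of $R[y_1,\ldots,y_N]$ at the center of $\nu$, and the boundary
components through that point are given by $y_1,\ldots,y_r$. The proper ideal
$I=(y_1,\ldots,y_r)R'$ contains every $\xi^e$ with $e\in M$ and $b(e)>0$. So it
contains $m$ and, by \eqref{binom}, all the $\xi^{\ell_j}-c_j$. For $i>r$ the
element $y_i$ is a Laurent monomial in the $\xi^{\ell_j}$, hence is congruent to
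an element of $k$ modulo $I$. Therefore $R'/I=k$. As $\dim R'\geq r$ by (C1),
the ring $R'$ is regular with parameters $y_1,\ldots,y_r$. Finally
$\dim R=\dim R'=r$ by (C2).
\end{proof}

\section{The semigroup of an Abhyankar valuation after toric
modification}\label{abh}

In this section $R$ is an excellent equicharacteristic local domain and $\nu$ is
an Abhyankar valuation of $R$. We assume $r\geq1$, since otherwise $R=K$.

By (C1) we have $\Phi\simeq\Z^r$, and $k_\nu$ is finitely generated over $k$.
Adjoin to $R$ liftings of generators of $k_\nu$ and localize at the center of
$\nu$. The resulting ring has residue field $k_\nu$. Its dimension is at most
$r$ by (C2) and at least $r$ by (C1). So \emph{we assume from now on that
$k=k_\nu$ and $\dim R=r$}. For the same reasons every $\nu$-modification of $R$
has residue field $k$ and dimension $r$.

\subsection{Monomial systems of parameters}\label{params}

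Lifting a basis of $\Phi$, choose a homomorphism $\Phi\to K^*$,
$\gamma\mapsto x^\gamma$, with $\nu(x^\gamma)=\gamma$. For a chart $\sigma$ with
basis $\gamma_1,\ldots,\gamma_r$ put
$x_\sigma=(x^{\gamma_1},\ldots,x^{\gamma_r})$. Let $R_\sigma$ be the
normalization of $R[x_\sigma]$, localized at the center of $\nu$, and let
$B_\sigma$ be the completion of $R_\sigma$. By (C3), $R_\sigma$ is an excellent
$\nu$-modification of $R$ and $B_\sigma$ is a normal local domain. For
$\sigma\subset\tau$ there are local homomorphisms $R_\sigma\subset R_\tau$ and
$B_\sigma\to B_\tau$.

\begin{proposition}\label{sop}
For large $\sigma$, the elements $x_\sigma$ form a system of parameters of
$R_\sigma$.
\end{proposition}

\begin{proof}
Let $S=\bigcup_\sigma R[x_\sigma]$, and let $J\subset S$ be the ideal generated
by the $x^\gamma$ with $\gamma>0$. Let $q$ be a prime of $S$ containing $J$, and
choose a valuation $\mu$ of $K$ dominating $S_q$. We have $\mu(x^\gamma)>0$
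whenever $\gamma>0$. So $\gamma\mapsto\mu(x^\gamma)$ is injective, and $\mu$ has
rational rank at least $r$. By (C1), applied to $R_{q\cap R}$, the prime
$q\cap R$ has height at least $r$, and so it is $m$.

Thus each member of a finite set of generators of $m$ has a power in $J$. For
large $\sigma$ these powers lie in the ideal $(x_\sigma)$ of $R[x_\sigma]$, and
then $R[x_\sigma]/(x_\sigma)$ is an artinian quotient of $R$. The normalization
is finite, so $R_\sigma/(x_\sigma)$ is artinian too.
\end{proof}

\subsection{The limit of the completions}\label{limit}

Fix a chart $\sigma_0$ beyond which Proposition \ref{sop} applies, and consider
only charts containing $\sigma_0$. Choose a coefficient field $k$ of
$B_{\sigma_0}$. Its image is a coefficient field of every $B_\sigma$. By (C6) we
have a power series ring
\[
A_\sigma=k[[x_\sigma]]\subset B_\sigma .
\]
These rings have the following three properties.
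\begin{enumerate}
\item[(i)] The $A_\sigma$-module $B_\sigma$ is generated by finitely many
elements of $R_\sigma$.
\item[(ii)] For $\sigma\subset\tau$, the map $B_\sigma\to B_\tau$ sends
$A_\sigma$ into $A_\tau$.
\item[(iii)] Every nonzero $a\in A_\sigma$ is a finite sum
$\sum u_jx^{\delta_j}$, with units $u_j$ of $A_\sigma$ and exponents
$\delta_1<\delta_2<\cdots$ in $\sigma$.
\end{enumerate}
Property (i) follows from (C6), because
$B_\sigma/(x_\sigma)=R_\sigma/(x_\sigma)$. Property (ii) holds by continuity,
the $x_\sigma$ being monomials in the $x_\tau$. For (iii), let the
$x^{\delta_j}$ be those monomials of the series $a$ which are minimal for
divisibility. They are finite in number, and we attach every other term of $a$
to one of them which divides it.

If $\tau$ contains $\sigma$ and the differences $\delta_j-\delta_1$, we can
factor out $x^{\delta_1}$ in (iii). By Lemma \ref{perron}, therefore,
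\begin{equation}\label{mono}
\text{for large $\tau$, the image of $a$ in $A_\tau$ is $x^{\delta_1}$ times a
unit.}
\end{equation}
In particular no map $A_\sigma\to A_\tau$ has a nonzero kernel. The kernel of
$B_\sigma\to B_\tau$ thus meets $A_\sigma$ in zero, and it is zero because
$B_\sigma$ is a domain integral over $A_\sigma$. We may now form the unions
\[
A=\bigcup_\sigma A_\sigma\ \subset\ B=\bigcup_\sigma B_\sigma .
\]
Let $F_\sigma\subset L_\sigma$ be the fraction fields of
$A_\sigma\subset B_\sigma$, and let $F\subset L$ be those of $A\subset B$. Every
$L_\sigma$ contains $K$.

\begin{proposition}\label{unique}
The ring $A$ is a valuation ring, and $B$ is the only valuation ring of $L$
which meets $F$ in $A$. Moreover $B\cap K=\bigcup_\sigma R_\sigma=R_\nu$.
\end{proposition}

\begin{proof}
By \eqref{mono} every nonzero element of $A$ is a unit times some $x^\delta$,
and $A$ contains $x^\gamma$ for all $\gamma\geq0$. So of any two elements of $A$
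one divides the other. The ring $B$ is normal and integral over $A$, hence is
the integral closure of $A$ in $L$. It is local, as a directed union of local
rings along local maps. The first assertion now follows from (C4).

By faithful flatness $B_\sigma\cap K=R_\sigma$. So $\bigcup R_\sigma=B\cap K$ is
a valuation ring of $K$. It is dominated by $R_\nu$, and hence equal to it.
\end{proof}

The valuation $\hat\nu$ of $B$ therefore extends $\nu$. It dominates every
$B_\sigma$, and its residue field is $k$, the common residue field of the
$B_\sigma$. By \eqref{mono},
\begin{equation}\label{valA}
\hat\nu(A_\sigma\setminus\{0\})\subset\sigma .
\end{equation}

\subsection{The norm}\label{normsec}

\begin{proposition}\label{norm}
The degree $n=[L:F]$ is finite. For large $\sigma$ we have
$n\hat\nu(f)\in\sigma$ for all nonzero $f\in B_\sigma$.
\end{proposition}

\begin{proof}
By (i), $L_\sigma$ is finite over $F_\sigma$ and is the compositum $F_\sigma K$.
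Hence $L_\sigma=F_\sigma L_{\sigma_0}$ and $L=FL_{\sigma_0}$. From a basis of
$L_{\sigma_0}/F_{\sigma_0}$ extract a basis $e_1,\ldots,e_n$ of $L/F$. The
finitely many discarded elements are combinations of the $e_i$, with
coefficients which lie in $F_\sigma$ for large $\sigma$. For such $\sigma$ the
$e_i$ also form a basis of $L_\sigma/F_\sigma$, and so for nonzero
$f\in B_\sigma$
\[
g:=N_{L/F}(f)=N_{L_\sigma/F_\sigma}(f).
\]
The element $g$ of $F_\sigma$ is integral over the normal ring $A_\sigma$, so it
belongs to $A_\sigma$. By \eqref{valA}, $\hat\nu(g)\in\sigma$.

It remains to recall why $\hat\nu(g)=n\hat\nu(f)$. Extend $\hat\nu$ to an
algebraic closure of $L$, and let $\iota$ be an $F$-embedding of $L$ in it. The
valuation $\hat\nu\circ\iota$ agrees with $\hat\nu$ on $F$, so its ring is $B$
by Proposition \ref{unique}. As $L/F$ is algebraic, some power of $f$ is an
element of $F$ times a unit of $B$. Hence $\hat\nu(\iota f)=\hat\nu(f)$. The
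norm is a product of $n$ such conjugates, with repetitions if $L/F$ is
inseparable.
\end{proof}

In order to divide by $n$ we must know that $\hat\nu$ takes its values in
$\Phi$. This follows from the fact that the formal fibers are reduced.

\begin{lemma}\label{root}
Let $S$ be a normal excellent local domain, and let $w\in\hat S$ be nonzero. If
$w^n\hat S=v\hat S$ with $v\in S$ and $n\geq1$, then $w\hat S$ is generated by
an element of $S$.
\end{lemma}

\begin{proof}
Write $vS=\bigcap p_i^{(a_i)}$, with distinct primes $p_i$ of height one. Let
$P$ be an associated prime of $\hat S/p_i\hat S$. This ring is reduced by (C3),
so $P$ is minimal over $p_i\hat S$ and $p_i\hat S_P=P\hat S_P$. By flatness $P$
lies over $p_i$. Thus $S_{p_i}\subset\hat S_P$ are discrete valuation rings with
a common uniformizer, and $a_i=n\ord_Pw$. Put
\[
I=\bigcap p_i^{(a_i/n)}=\{f\in S\mid f^n\in vS\}.
\]
For $f\in I$ we have $(f/w)^n\in\hat S$, so $I\hat S\subset w\hat S$ because
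$\hat S$ is normal. Conversely, by flatness the associated primes of
$\hat S/I\hat S$ are the primes $P$ just considered \cite[Theorem 23.2]{M}, and
$w\in I\hat S_P$ for each of them. Hence $I\hat S=w\hat S$. By Nakayama's lemma
one of the elements of $I$ generates this principal ideal.
\end{proof}

\begin{proposition}\label{regular}
For large $\sigma$, the semigroups of $\hat\nu$ on $B_\sigma$ and of $\nu$ on
$R_\sigma$ are both equal to $\sigma$, and $R_\sigma$ is regular with regular
system of parameters $x_\sigma$.
\end{proposition}

\begin{proof}
Take $\sigma$ as in Proposition \ref{norm}, and let $f\in B_\sigma$ be nonzero.
Then $\gamma=n\hat\nu(f)$ lies in $\sigma$. The quotient $f^n/x^\gamma$ is a
unit of $B$, hence of some $B_\tau$ with $\tau\supset\sigma$. By Lemma
\ref{root} applied to $R_\tau$, the element $f$ is a unit of $B_\tau$ times an
element of $R_\tau$. So $\hat\nu(f)\in\Phi$, and since $\sigma$ is saturated,
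$\hat\nu(f)\in\sigma$. Conversely each $\delta\in\sigma$ is the value of
$x^\delta\in R_\sigma$.

It follows that the ideal $(x_\sigma)$ and the maximal ideal of $B_\sigma$ have
the same set of values, namely $\sigma\setminus\{0\}$. They are equal by Lemma
\ref{chev}. Thus $R_\sigma/(x_\sigma)=B_\sigma/(x_\sigma)=k$, while
$\dim R_\sigma=r$.
\end{proof}

\subsection{Uniformization and the toric structure of the valuation ring}

We return to an arbitrary Abhyankar valuation and collect what has been proved.

\begin{theorem}\label{main}
Let $R$ be an excellent equicharacteristic local domain, and let $\nu$ be an
Abhyankar valuation of $R$ of rational rank $r$. Then $R_\nu$ is the union of a
sequence of $\nu$-modifications
\[
R\subset R^{(1)}\subset R^{(2)}\subset\cdots
\]
with the following properties for all $h\geq1$.
\begin{enumerate}
\item[a)] The ring $R^{(h)}$ is regular of dimension $r$, with residue field
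$k_\nu$. It has a regular system of parameters $x^{(h)}$ whose values form a
basis of $\Phi$.
\item[b)] The valuation $\nu$ is monomial in these parameters. Its semigroup on
$R^{(h)}$ is freely generated by their values, and $\gr_\nu R^{(h)}$ is the
polynomial ring over $k_\nu$ on their initial forms.
\item[c)] The $x^{(h)}$ are monomials in the $x^{(h+1)}$, with a unimodular
matrix of exponents, and $R^{(h+1)}$ is the localization of
$R^{(h)}[x^{(h+1)}]$ at the center of $\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Make the reduction explained at the beginning of this section. Since $\Phi$ is
countable, Lemma \ref{perron} gives charts
$\sigma_1\subset\sigma_2\subset\cdots$ with union $\Phi_{\geq0}$, to all of
which Proposition \ref{regular} applies. Put $R^{(h)}=R_{\sigma_h}$ and
$x^{(h)}=x_{\sigma_h}$. Then a) holds, and the union of the $R^{(h)}$ is $R_\nu$
by Proposition \ref{unique}.

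The completion of $R^{(h)}$ is $k_\nu[[x^{(h)}]]$, and by \eqref{mono} the value
of a series is the least value of its monomials. This gives b).

The first part of c) expresses the inclusion $\sigma_h\subset\sigma_{h+1}$. The
localization of $R^{(h)}[x^{(h+1)}]$ at the center of $\nu$ has dimension $r$,
and its maximal ideal is generated by $x^{(h+1)}$. So it is regular, hence
normal, and therefore contains $R^{(h+1)}$. The opposite inclusion is clear.
\end{proof}

We also recover the characterization of rational Abhyankar valuations by finite
generation. As in \cite[\S7.4]{Te2}, the modifications are followed by
completion and passage to a component.

\begin{corollary}\label{iff}
A rational valuation $\nu$ of an excellent equicharacteristic local domain $R$
is Abhyankar if and only if there is a $\nu$-modification $R'$ with the
following property: the semigroup of $\nu$ on $R'$ is finitely generated, and
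$\nu$ extends with the same semigroup to a rational valuation of the quotient of
$\widehat{R'}$ by a minimal prime.
\end{corollary}

\begin{proof}
If $\nu$ is Abhyankar, use Proposition \ref{regular}. Conversely, by Theorem
\ref{toric} the quotient in question has dimension $r$. The completion of an
excellent local domain is equidimensional \cite[7.8.3]{EGA}, so $\dim R'=r$.
Then $\dim R=r$ by (C2).
\end{proof}

\begin{remark}
{\small The condition on the completion is needed for the converse, even when
$R$ is complete. Following Osgood, embed $R=\C[[x,y,z]]$ in $\C[[s,t]]$ by
$x=s$, $y=st$, $z=se^t$. Restrict to it the monomial valuation with $\nu(s)=1$
and $\nu(t)=\sqrt2$. This valuation of $R$ is rational and is not Abhyankar, but
its semigroup on the localization of $R[y/x]$ is $\N+\N\sqrt2$.}
\end{remark}

\begin{example}
An example of Rond, discussed in \cite[\S8]{Te2}, shows why the norm must be
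taken far enough in the tower. Let $k$ have characteristic different from $2$,
and let $R=k[[x_1,x_2]][y]/(y^2-x_1^2-x_2^3)$. Give $x_1,x_2$ rationally
independent real values $0<w_1<w_2$. The monomial valuation has two extensions
to $R$. For either of them, the conjugate elements $x_1+y$ and $x_1-y$ have, in
some order, the values $w_1$ and $3w_2-w_1$. The second value is outside
$\N w_1+\N w_2$, although the value of the norm $-x_2^3$ is inside. After the
substitution $x_2=x_1x_2'$ the equation becomes $(y/x_1)^2=1+x_1{x_2'}^3$. The
two extensions now have different centers on the normalization, and the
completion sees only one of them.
\end{example}

\section{The case of mixed characteristic}\label{mixed}

The coefficient field served only to construct the rings $A_\sigma$. When there
is none, we arrange for the residue characteristic to be one of the monomials.

\begin{theorem}
Theorem \ref{main} holds for every excellent local domain $R$. In b), the word
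monomial then refers to expansions in the completion of $R^{(h)}$ whose
coefficients are units or zero.
\end{theorem}

\begin{proof}
We may assume that $K$ has characteristic $0$ and $k$ has characteristic $p>0$.
The reduction to $k=k_\nu$ and Subsection \ref{params} are unchanged. Complete
$\pi=\nu(p)>0$ to a family of $r$ rationally independent elements of $\Phi$, and
let $\Phi_0$ be the subgroup of finite index which they generate. Choose a
homomorphism $\Phi_0\to K^*$, $\gamma\mapsto z^\gamma$, with
$\nu(z^\gamma)=\gamma$ and $z^\pi=p$. The quotients $z^\gamma/x^\gamma$ form a
finitely generated group of units of $R_\nu$. After a $\nu$-modification we may
assume that they are units of $R$.

Take $\sigma_0$ as before, and containing $\pi$. By Cohen's theorem
\cite[\S29]{M} there are a complete discrete valuation ring $C$ with uniformizer
$p$ and a local homomorphism $C\to B_{\sigma_0}$ which is an isomorphism on
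residue fields. For $\sigma\supset\sigma_0$, the semigroup $\sigma\cap\Phi_0$ is
generated by finitely many nonzero elements
$\epsilon_1,\ldots,\epsilon_s$, by Gordan's lemma. Let $A_\sigma$ be the image
of
\[
C[[T_1,\ldots,T_s]]\to B_\sigma,\qquad T_j\mapsto z^{\epsilon_j}.
\]
This is a complete noetherian local domain with residue field $k$. Its maximal
ideal is generated by the $z^{\epsilon_j}$, because $p=z^\pi$. We check
(i)--(iii), with $z$ in place of $x$ and exponents in $\sigma\cap\Phi_0$.

The ideal generated by the $z^{\epsilon_j}$ in $R_\sigma$ contains a power of
each of the $x_\sigma$, so it has finite colength. This gives (i), by
\cite[Theorem 8.4]{M}. Property (ii) again holds by continuity. For (iii), let
$|\delta|$ be the sum of the coordinates of $\delta$ in the basis of $\sigma$.
Let $I_d\subset A_\sigma$ be the ideal generated by the $z^\delta$ with
$\delta\in\sigma\cap\Phi_0$ and $|\delta|\geq d$. The maximal ideal multiplies
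$I_d$ into $I_{d+1}$, and the $I_d$ tend to zero in the adic topology. By
successive approximation, every element of $A_\sigma$ is a series
$\sum c_\delta z^\delta$ in which each $c_\delta\in C$ is a unit or zero.
Grouping its terms as in Subsection \ref{limit} gives (iii).

The rest of Subsection \ref{limit} now applies, with $z^\delta$ in place of
$x^\delta$. In Subsection \ref{normsec}, the normality of $A_\sigma$ was used
once, to show that $\hat\nu(g)\in\sigma$ for a nonzero $g\in F_\sigma$ integral
over $A_\sigma$. This remains true. Indeed $A_\sigma[g]$ is a finite
$A_\sigma$-module, so there is a nonzero $c\in A_\sigma$ with $cg^d\in A_\sigma$
for all $d\geq0$. By \eqref{valA} we have $\hat\nu(c)+d\hat\nu(g)\in\sigma$ for
all $d$, so $\hat\nu(g)$ lies in $\Phi$ and has no negative coordinate.

Proposition \ref{regular} follows. So do the assertions of Theorem \ref{main},
except that the monomiality of $\nu$ remains to be checked. A nonzero series in
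the $x^{(h)}$ whose coefficients are units or zero can be grouped into a finite
sum of units times distinct monomials. These monomials have distinct values, so
the value of the series is the least of them.
\end{proof}

\section{Conclusion}

The hypothesis that $\nu$ is Abhyankar enters in three places. The finite
generation of $k_\nu$ allows us to make $\nu$ rational. The equality $r=\dim R$
makes monomials into a system of parameters. The finite generation of $\Phi$
allows their values to be a basis of the whole group, so that they generate a
saturated semigroup. When $r<\dim R$, the valuation induced on a finite
projection is no longer monomial with independent values, and the argument does
not apply. It also gives no bound on the chart beyond which Proposition
\ref{regular} holds, and makes no claim about the semigroup of $R$ itself.

\end{document}
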